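\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title{The dimension of the set of non-uniquely ergodic interval exchanges, classical and non-classical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost every non-classical interval exchange is uniquely ergodic. We determine the size of the exceptional set. For every irreducible generalized permutation, classical or not, it has Hausdorff codimension exactly $1/2$, unless the exchange is a return map of a flow on a torus. This answers a question of Chaika and Masur, who treated the hyperelliptic Rauzy classes.

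The result comes from a dichotomy for all orbit closures of translation surfaces. Either every minimal direction on every surface is uniquely ergodic, or on almost every surface the minimal non-ergodic directions have dimension $1/2$. The second case occurs exactly when the rank is at least two or the boundary contains a disconnected surface.
\end{abstract}

\maketitle

\section{Introduction}

An interval exchange can be drawn as two intervals $I_+$ and $I_-$ of equal length, joined by $d$ bands. It is classical if every band runs from $I_+$ to $I_-$. It is non-classical, in the terminology of Gadre \cite{Gad}, if some bands have both ends on $I_+$ and some have both ends on $I_-$. Following a band and then passing to the opposite interval defines a map $T$ of $I_+\sqcup I_-$ that preserves Lebesgue measure. These maps are the linear involutions without flips of \cite{DN}. In the classical case we restrict $T$ to $I_+$.

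The order of the bands is recorded by a generalized permutation $\pi$. The positive widths with sum one form an open polytope $W(\pi)$, of dimension $d-1$ in the classical case and $d-2$ otherwise. We always assume that $\pi$ is irreducible. For non-classical exchanges this is meant in the sense of Boissy and Lanneau \cite{BL}, which is called strong irreducibility in \cite{Gad}. Then $T$ is a return map of the vertical flow on a translation surface, whose genus $\tilde g(\pi)$ depends only on $\pi$. In the non-classical case this surface is the orientation double cover of a quadratic differential.

\subsection{The exceptional set in Keane's conjecture:}
Masur \cite{Mas82} and Veech \cite{Vee} proved that almost every classical exchange is uniquely ergodic. Gadre \cite{Gad} proved uniform distortion and normality for the Rauzy expansions of non-classical exchanges, and deduced the analogous statement for them. Uniform distortion was also obtained in \cite{AR}. These theorems say that the exceptional set has measure zero. We compute its dimension.

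Masur and Smillie \cite{MS} showed that in each component of a stratum, the non-ergodic directions on almost every surface have a constant dimension, which is positive outside a few small strata. Masur \cite{Mas92} bounded the dimension by $1/2$ on every surface, and Cheung \cite{Che} showed that the bound is attained by certain pairs of slit tori; see also \cite{CHM}. The constant was shown to be $1/2$ for $\mathcal H(2)$ by Athreya and Chaika \cite{AC}, and for the hyperelliptic components by Chaika and Masur \cite{CM}, who asked about the other Rauzy classes. Recently Wei \cite{Wei} added one non-hyperelliptic component of $\mathcal H(g-1,g-1)$ for each $g\ge3$. Our first theorem covers all cases.

\begin{theorem}\label{exchanges}
Let $\pi$ be irreducible, classical or non-classical. If $\tilde g(\pi)=1$, every minimal exchange with combinatorics $\pi$ is uniquely ergodic. If $\tilde g(\pi)\ge2$, then in every nonempty open subset of $W(\pi)$, the widths for which $T$ is not uniquely ergodic form a set of Hausdorff dimension
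\[
\dim W(\pi)-\tfrac12 .
\]
So do the widths for which $T$ is minimal and Lebesgue measure is not ergodic.
\end{theorem}

Thus the dimension is $d-5/2$ for all non-classical exchanges, except those of the stratum $\Q(-1^4)$ with marked points.

\subsection{Orbit closures:}
The proof does not use the classification of strata, and it applies to every $GL^+(2,\R)$-orbit closure $\M$ of translation surfaces. Call $\M$ \emph{separable} if it has rank at least two, or if its boundary in the sense of Mirzakhani and Wright \cite{MW} contains a disconnected surface.

\begin{theorem}[Dichotomy]\label{dichotomy}
Let $\M$ be an orbit closure.
\begin{enumerate}
\item If $\M$ is not separable, every minimal direction on every surface in $\M$ is uniquely ergodic.
\item If $\M$ is separable, then for almost every $X\in\M$, the directions in which the flow is minimal and not ergodic for area meet every open arc in a set of Hausdorff dimension $1/2$.
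\end{enumerate}
\end{theorem}

So a single minimal, non-uniquely ergodic direction on a single surface of $\M$ forces the largest possible dimension on almost every surface of $\M$.

\begin{corollary}\label{constant}
The Masur--Smillie constant is $1/2$ for every component of every stratum of abelian differentials of genus at least two. It is $1/2$ for the foliations in every component of every stratum of non-square quadratic differentials, other than $\Q(-1^4)$, $\Q(2,-1,-1)$ and $\Q(2,2)$, with or without marked points. In these three strata every foliation without saddle connections is uniquely ergodic.
\end{corollary}

The last two strata are not exceptions in Theorem~\ref{exchanges}, because invariant measures of $T$ live on the orientation cover and need not descend to the foliation.

In Theorem~\ref{dichotomy}(2), ``almost every'' cannot be replaced by ``every'', since strata contain Veech surfaces. We do not describe the exceptional surfaces. For the eigenform loci of non-square discriminant in $\mathcal H(1,1)$, Wei and Yang \cite{WY} do so completely. We also do not address the question in \cite{CM} about exchanges with a prescribed number of ergodic measures.

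\subsection{The approach:}
Our directions are limits of sequences of splittings of the surface with summable exchange of area. This criterion, and the use of successive disjoint cylinders to satisfy it, are due to Masur and Smillie \cite{MS}. Reaching dimension $1/2$ with a tree of splittings is Cheung's idea \cite{Che}. The difficulty is to show that most nodes of the tree have enough children. Wei \cite{Wei} controls the losses by averaging over the root, and we also average.

The new point is that the passage from one splitting to the next is reversible and preserves a finite measure. As long as the permitted exchange of area stays fixed, Poincar\'e recurrence supplies all the children. Geometry is needed only on the rare occasions when the permitted exchange is lowered, and then it suffices to find one move of polynomial size from most splittings. In rank at least two this comes from the spectral gap on the boundary of $\M$. In rank one it comes from a linear flow on a torus.

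\subsection{Outline of the paper:}
Section~\ref{closures} lists the results that we quote. Section~\ref{splittings} defines splittings and moves, and states the main technical result, Theorem~\ref{moves}. Sections~\ref{thick} and~\ref{boundary} study surfaces with short vertical saddle connections. Theorem~\ref{moves} is proved in Section~\ref{higher} for rank at least two and in Section~\ref{rankone} for rank one. The latter section also proves Theorem~\ref{dichotomy}(1). Section~\ref{dimension} proves Theorem~\ref{dichotomy}(2), and Section~\ref{iet} returns to interval exchanges.

\section{Orbit closures}\label{closures}

A translation surface $X$ comes with a nonempty finite set $\Sigma$ of singular points, which may include marked points. Its period class is $x+iy\in H^1(X,\Sigma;\C)$. We write $u\times v$ for the determinant of two vectors, and
\[
g_t(x,y)=(e^tx,e^{-t}y),\qquad n_s(x,y)=(x,y+sx).
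\]
If $\gamma$ is the core curve of a cylinder, $\gamma^*\in H^1(X,\Sigma;\R)$ counts signed crossings with $\gamma$. Parallel cores are oriented alike.

By \cite{EMi,EMM}, an orbit closure $\M$ is locally $V\otimes\C$ for a subspace $V\subset H^1(X,\Sigma;\R)$, or a finite union of such branches along a null set of self-crossing points. Lebesgue measure on $V\otimes\C$ induces an ergodic $SL(2,\R)$-invariant probability measure $\mu$ on the area one locus. The image $p(V)$ of $V$ in absolute cohomology is symplectic \cite{AEM}, and the \emph{rank} is half its dimension. Two curves are \emph{$\M$-parallel} if they are proportional as functionals on $V$. A linear path of surfaces that starts in $\M$ with velocity in $V\otimes\C$ stays in $\M$.

The letter $C$ denotes positive constants depending only on $\M$. We use the following results. Where a source excludes marked points, they can be turned into zeros by passing to a branched cover.

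\begin{itemize}
\item[(F1)] \cite{Wri} If $\cD$ is the set of all cylinders in one direction, with widths $h_D$, then $\sum_{D\in\cD}h_D\gamma_D^*\in V$. In rank one, every direction containing a cylinder is a union of cylinders.
\item[(F2)] \cite{MW} Only finitely many ratios of circumferences of $\M$-parallel cylinders occur in $\M$.
\item[(F3)] \cite{Doz} The surfaces with two non-parallel saddle connections of lengths at most $\epsilon_1$ and $\epsilon_2$ have $\mu$-measure at most $C\epsilon_1^2\epsilon_2^2$.
\item[(F4)] \cite{AG} There is $\theta>0$ such that $|\langle f\circ g_t,h\rangle|\le Ce^{-\theta |t|}\|f\|\|h\|$ for rotation invariant $f,h\in L^2(\mu)$ of mean zero.
\item[(F5)] \cite[Theorems 1.2 and 1.3, Corollary 7.4]{CW} The boundary $\partial\M$ is a finite union of irreducible invariant varieties of possibly disconnected surfaces, locally linear in period coordinates. If $X_n\to X_\infty$, collapse maps identify $H^1(X_\infty,\Sigma)$ with the annihilator $\Ann$ of the vanishing cycles of $X_n$. Along a subsequence, $V(X_n)\cap\Ann$ is the tangent space of one fixed branch of $\partial\M$ through $X_\infty$. In particular it contains the real and imaginary parts of the periods of $X_\infty$.

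Each boundary variety is a product of \emph{prime} ones, after labelling the components. On a prime variety the ratios of the areas of the components are constant. Its projection to one component lies in an orbit closure and contains a dense open subset of it.
\end{itemize}

Convergence in (F5) means that the flat structures converge away from the singular points of $X_\infty$, and that the injectivity radius tends to zero on the rest of $X_n$ \cite[Definition 2.2]{MW}. Cylinders whose circumference tends to zero disappear in the limit.

\section{Splittings and moves}\label{splittings}

\subsection{Pieces and blocks:}
Suppose that $X\in\M$ is not a self-crossing point, that it has a vertical cylinder, and that its vertical saddle connections are all $\M$-parallel. Let $w$ be the core of a vertical cylinder of greatest circumference. We use the same letter for its holonomy. Cutting along all vertical saddle connections divides $X$ into a bounded number of \emph{pieces}. Put
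\[
V_0=\{v\in V: v(w)=0\},
\]
and note that $x\in V_0$. A class $v\in V_0$ vanishes on every cut. So for each union $U$ of pieces it has a restriction $v|_U\in H^1(X,\Sigma;\R)$, which is zero off $U$. Call $U$ \emph{free} if $v|_U\in V_0$ for all $v\in V_0$, and then let $V_U$ be the space of these restrictions. Free unions are closed under complements and intersections.

We call $X$ \emph{vertically generic} if, in addition, the union $\cC$ of its vertical cylinders is free. The minimal nonempty free unions in $X\setminus\cC$ are then the \emph{blocks}. We call $X$ \emph{generic} if it becomes vertically generic whenever a cylinder direction is rotated to the vertical. This condition is $GL^+(2,\R)$-invariant, and it gives pieces and blocks in every cylinder direction.

\begin{lemma}
Almost every surface in $\M$ is generic.
\end{lemma}
\begin{proof}
Two curves that are not $\M$-parallel are parallel only on a null set. For freeness, work in a period chart and fix the topological type of the set of all cylinders $D$ in a direction, with cores $\gamma_D$ and crossing saddle connections $\sigma_D$. There are countably many types, so we may assume that this one occurs on a set of positive measure. The width of $D$ is proportional to $w\times\sigma_D$. By (F1),
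\[
\sum_D\bigl(x(w)y(\sigma_D)-y(w)x(\sigma_D)\bigr)\gamma_D^*\in V
\]
on that set. The condition is polynomial, so it holds for all $x,y\in V$. Taking $y=v\in V_0$ and $x(w)=1$ shows that $v|_{\cC}\in V$.
\end{proof}

If $U$ is free, then $x|_U\in V$. So we can stretch $U$ horizontally by any factor, or apply $n_s$ to $U$ alone, and stay in $\M$. These operations keep $V$, the vertical saddle connections, the pieces and the blocks. Each such line of deformations has only countably many self-crossing points, and we always choose parameters that avoid them.

\subsection{The space of splittings:}
Consider pairs $(X,w)$, where $w$ is the holonomy of a cylinder on $X$. Summing over $w$ lifts the measure on $\M$ to these pairs. Disintegrating it over $w\in\R^2$ gives a measure $\hat\nu$ on the surfaces that have a cylinder with holonomy $(0,1)$. In period charts it is Lebesgue measure on the affine subspaces defined by that condition. It is $n_s$-invariant and homogeneous under horizontal stretching, so it induces an $n_s$-invariant measure $\nu$ on those of area one. The measure on area one pairs is $dw\otimes\nu$. The number of cylinders of circumference at most one is $\mu$-integrable \cite{EM}, so $\nu$ is finite.

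A \emph{splitting} of a generic surface of area one is a pair $(w,P)$. Here $w$ is the holonomy, with either sign, of a longest cylinder in some direction, and $P$ is a union of pieces in that direction. Let $Y$ be the space of surfaces with a splitting for which $w=(0,1)$. Summing over $P$, we regard $\nu$ as a finite $n_s$-invariant measure on $Y$. We write $Y_\eta$ for the image of $Y$ under the map $g_t$ that makes $w=(0,\eta)$, and we transport $\nu$ and $\hat\nu$ along with it.

\subsection{Moves:}
A \emph{move} is a surface with two splittings $(w,P)$ and $(w',P')$ such that $c=w\times w'>0$. We consider moves up to $SL(2,\R)$, and normalize them by $w=(0,1)$ and $w'=(-c,0)$. The \emph{reverse} $\iota e$ of a move $e$ goes from $(w',P')$ to $(-w,P)$.

Fix $c_0>0$. A \emph{family} is a measurable set $E$ of moves, invariant under changing the signs of both vectors, with two properties:
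\begin{itemize}
\item $c\le1/c_0$ on $E$;
\item if two different moves of $E$, or two different moves of $\iota E$, start from the same splitting of the same surface, their second vectors satisfy $|w'\times w''|\ge c_0$.
\end{itemize}
Then $\iota E$ is also a family, and $\iota^2E=E$. Forgetting the second splitting identifies $E$ with a subset of $Y$. If $w'$ and $w''$ become horizontal at times $s'$ and $s''$ of the flow $n_s$, then $|w'\times w''|=c'c''|s'-s''|$. So successive visits to $E$ are at least $c_0^3$ apart.

Thus $E$ is a cross-section, and it carries a finite measure $\bar\nu$ with $d\nu=ds\,d\bar\nu$ on flow boxes. The first return map of $E$ preserves $\bar\nu$, and the integral of the return time is at most $\nu(Y)$.

\begin{lemma}\label{reverse}
The map $\iota:E\to\iota E$ preserves $\bar\nu$.
\end{lemma}
\begin{proof}
Lift $\mu$ to the surfaces with a move of $E$, not normalized. Since $dw\,ds$ is a Haar measure on $SL(2,\R)$, the lift is the product of Haar measure and $\bar\nu$. Reversal does not change the surface, so it preserves the lift. In product coordinates it is $(h,e)\mapsto(hh_e,\iota e)$ for some $h_e\in SL(2,\R)$, and Haar measure is right invariant.
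\end{proof}

\begin{theorem}\label{moves}
Let $\M$ be separable. There are $b\ge1$ and $c_0,\delta_0\in(0,1)$ with the following property. For every positive sequence with $\delta_j\le\delta_{j-1}^2$, there are families $E_1,E_2,\dots$ such that:
\begin{enumerate}
\item every move in $E_j$ has $c\ge\delta_j^b$ and $\area(P\triangle P')\le\delta_{j-1}/c_0$, and the areas of $P$ and $P'$ lie in $[c_0,1-c_0]$;
\item $\bar\nu(E_1)\ge\delta_1^b$;
\item for $j\ge2$, the points of $\iota E_{j-1}$ whose $n_s$-orbit misses $E_j$ for $0\le s\le\delta_j^{-b}$ have $\bar\nu$-measure at most $\delta_j/c_0$.
\end{enumerate}
\end{theorem}

\section{Thick pieces}\label{thick}

\begin{lemma}\label{box}
Let $\eta$ be small and $0<\alpha\le\beta$. Consider the surfaces in $Y_\eta$ with $\area\cC\ge2/5$ that have a non-vertical saddle connection with $|x|\le\alpha$ and $|y|\le\beta$. They have measure at most $C\alpha\beta$.
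\end{lemma}
\begin{proof}
Applying $g_t$, which only decreases $\eta$, we may assume $\alpha=\beta$. Apply $g_t$ for $0\le t\le1$ to these surfaces, and then all rotations. The resulting pairs $(X,w)$ have measure at least $\eta^2/C$ times the measure to be bounded. Each $X$ has non-parallel saddle connections of lengths at most $\eta$ and $4\alpha$. Each $X$ occurs with boundedly many $w$: every such direction contains a cylinder of area at least $1/C$ and circumference at most $\eta$, and two such cylinders cannot cross. Now apply (F3).
\end{proof}

Let $Z$ be a union of pieces, none of which is a cylinder. An \emph{interior} saddle connection of $Z$ is a non-vertical one contained in one of these pieces. We call $Z$ \emph{$\kappa$-thick} if they all have length at least $\kappa$. The next lemma is the non-divergence argument of \cite{KMS,MiW}, carried out inside a piece.

\begin{lemma}\label{nondiv}
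For every $a>0$ there are $\rho>\kappa>0$ with the following property. Suppose that all pieces of $Z$ have area at least $a$, and that all vertical saddle connections have length at most $\kappa$. Let $J$ be an interval such that each interior saddle connection has length at least $\rho$ in $n_sX$ for some $s\in J$. Then $n_sZ$ is $\kappa$-thick for at least half of the $s\in J$.
\end{lemma}
\begin{proof}
Let $m$ bound the number of pieces, triangles and pairwise non-crossing saddle connections. Take $m\rho^2<a$, put $\epsilon_k=\vartheta^{m+1-k}\rho$ for a small $\vartheta$, and let $\kappa=\epsilon_1$. We work in one piece. Call an interior saddle connection \emph{$k$-isolated} at time $s$ if it has length at most $\epsilon_k$ and is crossed by no interior saddle connection of length at most $\epsilon_{k+1}/2$.

Suppose the piece is not thick at time $s$. Take the largest $k$ for which there is a system of $k$ non-crossing interior saddle connections of length at most $\epsilon_k$. By area, some complementary region $\Omega$ of the system is not a triangle. Let $\gamma$ be a member of the system on its boundary. We claim that $\gamma$ is $k$-isolated.

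If not, there is a segment of length at most $\epsilon_{k+1}/2$ in $\Omega$, from $\gamma$ to a side or a singular point of $\Omega$. Extend it along the sides at its ends to the vertices on its left, and likewise to those on its right. Pull these two paths tight in $\Omega$. They have length at most $\epsilon_{k+1}/2+2\epsilon_k$, so by maximality of $k$ they consist of sides of $\Omega$. With the end sides they bound a polygon of perimeter at most $\epsilon_{k+1}+6\epsilon_k$, which is not a triangle. A diagonal of this polygon contradicts maximality.

Now fix $k$. For each $\gamma$ that is $k$-isolated at some time in $J$, let $I_\gamma\subset I'_\gamma$ be the sets of times in $J$ at which its length is at most $\epsilon_k$ and $\epsilon_{k+1}/6$. Since $\gamma$ reaches length $\rho$, we have $|I_\gamma|\le C\vartheta|I'_\gamma|$. Suppose that $I'_\gamma$ meets $I'_{\gamma'}$ and that $|x(\gamma')|\le|x(\gamma)|$. At a time when $\gamma$ is $k$-isolated, $\gamma'$ then has length at most $\epsilon_{k+1}/2$, so the two do not cross. Hence the intervals $I'_\gamma$ overlap at most $m$ times, and $\sum|I_\gamma|\le Cm\vartheta|J|$. Sum over $k$ and over the pieces, and take $\vartheta$ small.
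\end{proof}

The hypothesis on $J$ holds for all long enough intervals $[0,L]$, because only finitely many saddle connections are shorter than $\rho$.

In a triangulation of $Z$ by saddle connections, call a triangle \emph{thin} if it has a side on the boundary of its piece, and \emph{fat} otherwise. The triangulation is \emph{$L$-good} if all edges have length at most $L$, fat triangles have area at least $1/L$, and thin triangles have horizontal width at least $1/L$.

\begin{lemma}\label{good}
Given $\kappa$ and $A$, there is $L$ such that every $\kappa$-thick $Z$ of area at most $A$, with sufficiently short vertical edges, has an $L$-good triangulation. For each $L$, the number of $L$-good triangulations of a subsurface with sufficiently short vertical edges is bounded.
\end{lemma}
\begin{proof}
Double a piece along its boundary. A path in the piece between singular points, with nonzero horizontal holonomy, has length at least $\kappa$. So the disc having a boundary edge as diameter meets no other singular point or boundary edge. The boundary edges therefore belong to the Delaunay triangulation of the double.

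The circumradii are at most the greatest distance $r$ from a point to the singular set. If $r$ is large compared with $\sqrt A$, the double contains a cylinder of width comparable to $r$ and circumference $O(A/r)$ \cite[Sections 4 and 5]{MS}. This cylinder is too wide to cross a boundary edge, so we may assume that it lies in the piece. It is not vertical, since the piece is not a cylinder. Thus its circumference is at least $\kappa$, and $r=O(A/\kappa)$. The area of a triangle is the product of its sides divided by four times its circumradius. This gives the remaining bounds.

For the last assertion, follow a segment of length $\ell$ through one good triangulation. Thin triangles come in chains of bounded length, because a closed chain would make the piece a cylinder. They turn the crossed edge by a negligible angle. Each fat triangle turns it by a definite angle. The crossed edges, oriented across the segment, point into a fixed half-plane. So there are boundedly many consecutive turns in the same sense, and each change of sense costs a definite length. Hence the segment crosses $O(1+\ell)$ triangles. This bounds the number of saddle connections of length at most $L$.
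\end{proof}

Let $Q$ be a piece with a good triangulation. Let $z$ be a complex cocycle that vanishes on its vertical edges and is close to its periods. In $z$ the thin triangles collapse to segments, and the fat triangles glue to a closed connected translation surface $Q(z)$. Its relative cohomology is the space of cocycles on $Q$ that vanish on the vertical edges. We write $\langle u,v\rangle_Q$ for the intersection form on this space.

\section{Blocks and the boundary}\label{boundary}

\begin{lemma}\label{limit}
Let $X_n$ be vertically generic, with vertical cylinders of width at most one and vertical saddle connections whose lengths tend to zero. Suppose that $X_n\setminus\cC$ is nonempty, of bounded area, and $\kappa$-thick for a fixed $\kappa$. Choose good triangulations. Along a subsequence, they have the same combinatorics, their periods converge to a cocycle $z$, and $X_n\to\bigsqcup_QQ(z)$. Moreover $V_{X_n\setminus\cC}$ is a fixed space $V_\infty$, the tangent space of a branch of $\partial\M$ at the limit.
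\end{lemma}
\begin{proof}
The convergence is clear from the triangles. The space $\Ann$ consists of the cocycles that vanish on the vertical edges and on $\cC$. Since $\cC$ is free, $V\cap\Ann=V_{X_n\setminus\cC}$. Apply (F5).
\end{proof}

\begin{lemma}\label{areas}
Let $Q$ and $Q'$ be pieces in one block $Z$ of a vertically generic surface. The ratio $\varrho=\area Q'/\area Q$ lies in a finite set depending only on $\M$, and $\langle\cdot,\cdot\rangle_{Q'}=\varrho\langle\cdot,\cdot\rangle_Q$ on $V_Z$.
\end{lemma}
\begin{proof}
Stretch each block so that its smallest piece has area one. Apply $g_t$ with $t\to\infty$, squeeze the cylinders, and shear each block to make it thick by Lemma~\ref{nondiv}. This changes neither $\varrho$ nor $V_Z$, and Lemma~\ref{limit} applies. The prime factors of the boundary variety give free unions of pieces, so $Z$ lies in one of them. By (F5), the ratio of the areas of $Q'(z')$ and $Q(z')$ is constant for $z'$ near $z$ in $V_\infty\otimes\C$, and there are finitely many possible constants. The area of $Q(z')$ is $\langle\operatorname{Re}z',\operatorname{Im}z'\rangle_Q$, which gives the identity.
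\end{proof}

So there is $a>0$ such that every piece of a block of area at least $2/5$ has area at least $a$. From now on $\kappa$ and $\rho$ are the constants of Lemma~\ref{nondiv} for this $a$. A \emph{thick block} is a $\kappa$-thick block with area in $[2/5,2]$, equipped with a good triangulation.

\begin{lemma}\label{xi}
Let $X$ be vertically generic.
\begin{enumerate}
\item Every vertical saddle connection has length at most $C|w|$.
\item If $|w|$ is small and $Z$ is a thick block, there is $\xi\in V$ with $\xi(w)=1$ and $|\xi(e)|\le C$ for all edges $e$ of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that all blocks are thick, the cylinders have width at most one, and all vertical saddle connections are sufficiently short. We claim that $\xi$ can be chosen bounded on all edges of all blocks, including their vertical edges.

Otherwise there is a sequence $X_n$ as in Lemma~\ref{limit} for which the least Euclidean norm $\|\xi_n\|$ on these edges tends to infinity. On these edges the minimizer $\xi_n$ is orthogonal to $V_\infty$. So we may assume that $v_n=\xi_n/\|\xi_n\|$ converges there to a unit vector $v\perp V_\infty$.

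For a small fixed $s>0$, consider $X_n'=X_n+isv_n$. This deformation lengthens all vertical saddle connections by a common factor and twists the cylinders. Fat triangles stay uniformly non-degenerate, and thin triangles keep their widths. So $X_n'$ is defined and lies in $\M$. Its longest vertical circumference is $|w_n|+s/\|\xi_n\|$, which tends to zero. Thus the cylinders disappear, and $X_n'$ converges to the surface glued from those triangles that are non-degenerate in $z+isv$.

In this degeneration $w_n$ is a vanishing cycle. By (F5), the real and imaginary parts of the limiting periods lie in $V_0$. Hence $z+isv\in V_\infty\otimes\C$. Since $z\in V_\infty\otimes\C$, we get $v\in V_\infty$, a contradiction. This proves the claim.

For a vertical saddle connection $e$ we have $|e|=|\xi(e)|\,|w|$. If $e$ bounds a cylinder, then $|e|\le|w|$. Every $X$ can be put in the special position above by $g_t$, stretches and shears, so (1) follows. In (2), the vertical saddle connections are short by (1), and only the cylinders and the other blocks need to be moved.
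\end{proof}

Let $Z$ be a thick block, with $w=(0,\eta)$ and $\eta$ small. Choose $\xi$ of least norm on the edges of $Z$, and put
\begin{equation}\label{collapse}
z=\bigl(x+i(y-\eta\xi)\bigr)\big|_Z\in V_Z\otimes\C .
\end{equation}
On each edge, $z$ is within $C\eta$ of the periods of $X$. Choose a piece $Q$ of $Z$, and let $\cT$ be the space of restrictions to $Q$ of the classes in $V_Z$.

A \emph{chart} consists of a combinatorial type of triangulated block with a chosen piece $Q$, a space $V_Z$, a ball $B\subset V_Z\otimes\C$, and an orbit closure $\N$. We require that $z'\mapsto Q(z')$ maps $B$ onto a relatively compact open subset of a branch of $\N$ with tangent space $\cT$.

\begin{lemma}\label{charts}
There are finitely many charts such that, for small $\eta$, every thick block has the type and the space $V_Z$ of one of them, with $z\in B$.
\end{lemma}
\begin{proof}
Take any sequence of thick blocks with $\eta\to0$, and put the rest of each surface in special position. By Lemma~\ref{limit} and (F5), a subsequence lies in a single chart. Here $\N$ is the closure of the projection of the boundary variety to the component $Q$, and $\cT$ is the projection of $V_\infty$. Countably many charts suffice for this purpose, so enumerate them. If the lemma failed, we could choose the $n$-th block with $\eta<1/n$ outside the first $n$ charts, which is a contradiction.
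\end{proof}

\section{Proof of Theorem~\ref{moves} in rank at least two}\label{higher}

The plan is to fill almost all of a block by cylinders in a single new direction. We first find such cylinders in the boundary.

Let $\N$ be an orbit closure. On a surface of $\N$ that is not a self-crossing point, a \emph{twisting set} is a nonempty set of $\N$-parallel cylinders such that $\sum t_j\gamma_j^*$ is tangent to $\N$ for some $t_j>0$. These exist by (F1). Call it \emph{minimal} if it has the least number of cylinders among all twisting sets on all such surfaces.

\begin{lemma}\label{big}
There are $C,\theta>0$, depending on $\N$, such that the following holds for small $\delta$ and all $R\ge1$. Outside a set of measure $C\delta^{-C}R^{-\theta}$, every area one surface in $\N$ has a minimal twisting set of total area at least $1-\delta$, whose cylinders have area at least $\delta$ and circumference at most $R$.
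\end{lemma}
\begin{proof}
Minimal twisting sets persist under small deformations, so there is one on a generic surface $X_0$. Make it horizontal, and triangulate $X_0$ using its boundary saddle connections as edges. Put $\tau=\sum t_j\gamma_j^*$. For all $h\ge0$, and all $v$ in a small fixed ball of the complex tangent space, the triangulation stays non-degenerate on $X_0+ih\tau+v\in\N$.

For large $h$, the cylinders of the set have bounded circumference and area comparable to $h$. They are the only cylinders of large modulus, and the rest of the surface has bounded geometry and area. So the map $v\mapsto X_0+ih\tau+v$ is boundedly finite-to-one. Take $h=C/\delta$ and rescale. This shows that the set $U$ of surfaces satisfying the conclusion with $R=1$ has measure at least $\delta^C/C$.

Let $F$ be the exceptional set for $R=e^t$. Both $F$ and $U$ are rotation invariant, and $g_tF\cap U=\emptyset$. By (F4), their measures satisfy $|F||U|\le CR^{-\theta}\sqrt{|F||U|}$.
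\end{proof}

Call a cylinder direction on a generic area one surface \emph{balanced} if its cylinders have total area at least $2/5$ and it has a block $Z$ of area at least $2/5$. This block is unique and has area at most $3/5$.

\begin{proposition}\label{fill}
There is $b$ such that the following holds for small $\delta$. Consider the surfaces in $Y$ whose vertical direction is balanced, with $0.45\le\area Z\le0.55$. Outside a set of measure $C\delta$, each has a second balanced direction, with vector $w'=(-c,y')$ and block $Z'$, such that
\[
Z\cup Z'=X,\qquad \area(Z\cap Z')\le2\delta,\qquad \delta^b\le c\le1,\qquad |y'/c|\le\delta^{-b}.
\]
\end{proposition}

\begin{proof}
Let $R\ge1/\delta$ be a power of $1/\delta$ so large that the bound in Lemma~\ref{big} is at most $\delta$ for each $\N$ in Lemma~\ref{charts}. Put $\eta=R^{-5}$. In Steps 1--3, $X$ is generic, $w=(0,\eta)$, and $Z$ is a thick block. We assume there that $Q(z)$, rescaled to area one, satisfies the conclusion of Lemma~\ref{big}.

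\subsection*{\it Step 1: The cylinders persist.}
The cylinders of the twisting set of $Q(z)$ have circumference between $1/C$ and $CR$, and width at least $\delta/CR$. Each core crosses at most $CR$ triangles. Develop one period of this strip of triangles in the plane. Do the same for the corresponding strip in $Q$, which has some thin triangles inserted.

By \eqref{collapse}, the vertices and the holonomy of the core move by at most $C\eta R$. So the signed distances of the vertices from the core line change by at most $C\eta R^2$. Hence $Q$ contains corresponding distinct cylinders $D_j$, with cores $\gamma_j$, each smaller in area by at most $C\eta R^3$. Their total area is at least $(1-2\delta)\area Q$. Under the identification of cohomology, $\sum t_j\gamma_j^*\in\cT$ and $\gamma_i^*(\gamma_j)=0$. The $\gamma_j$ are proportional on $\cT$.

\subsection*{\it Step 2: They are parallel on $X$.}
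Let $\cD$ be the set of all cylinders on $X$ parallel to $D_1$, and put $\tau=\sum_{D\in\cD}h_D\gamma_D^*\in V$. The class $x|_{X\setminus Z}$ lies in $V$ and vanishes on $\gamma_1$. So it vanishes on every saddle connection and core parallel to $\gamma_1$. On such a curve it measures the horizontal distance travelled outside $Z$. Hence all these curves lie in $Z$.

It follows that $\tau(w)=0$, so $\tau$ vanishes on each vertical saddle connection. The crossings of a segment with the cores of $\cD$ all have the same sign, so there are none. Thus each $D\in\cD$ lies in one piece of $Z$, and $\tau\in V_Z$. Since $\tau(\gamma_1)=0$, also $\tau(\gamma_j)=0$ for every $j$. By the same argument with signs, either $D_j\in\cD$ or $\gamma_j$ misses all cylinders of $\cD$.

Choose $v\in V_Z$ whose restriction to $Q$ is $\sum t_j\gamma_j^*$. Then $v(\gamma_1)=0$. Since $X$ is generic, the restriction of $v$ to the cylinders of $\cD$ lies in $V$. It is supported in $Z$, so it lies in $V_Z$. Its restriction to $Q$ is
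\[
\sum_{D_j\in\cD}t_j\gamma_j^*\in\cT .
\]
By minimality of the twisting set, every $D_j$ belongs to $\cD$.

\subsection*{\it Step 3: The new block.}
For each piece $Q'$ of $Z$, the number $\langle\tau,x\rangle_{Q'}$ is $\area(\cD\cap Q')$ times a nonzero factor depending only on the direction of $\cD$. By Lemma~\ref{areas}, $\cD$ occupies the same proportion of every piece of $Z$. So
\begin{equation}\label{filled}
\area\cD\ge(1-2\delta)\area Z .
\end{equation}
By (F2), the vector $w'$ of this direction has length at most $CR$.

Now cut $X$ in the direction of $\cD$. The cuts lie in $Z$. So each vertical piece outside $Z$ lies, with its vertical boundary edges, in one new piece, which is not a cylinder of $\cD$. Since $w$ and $\gamma_1$ are not parallel, there is $v\in V$ with $v(\gamma_1)=0$ and $v(w)\ne0$. Suppose two of these vertical edges lay in different new blocks. The restriction of $v$ to one block would be a class in $V$ that vanishes on exactly one of the two edges. This is impossible, as they are $\M$-parallel. So one new block $Z'$ contains $X\setminus Z$, and $Z\cap Z'\subset Z\setminus\cD$.

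\subsection*{\it Step 4: Most thick blocks can be filled.}
Call a thick block \emph{bad} if there is no direction with the properties found in Steps 2 and 3. Let $F$ be the set of generic surfaces of area at most $2$, with $w=(0,\eta)$ and a bad thick block. We claim that $\hat\nu(F)\le C\delta$.

It suffices to treat one chart. Let $\Omega\subset B$ be the set of $z$ for which $Q(z)$ is exceptional in Lemma~\ref{big}. The map from $B$ to $\N$ is a linear surjection followed by a relatively compact period chart. So $\Omega$ has Lebesgue measure at most $C\delta$. By Steps 1--3, bad blocks have $z\in\Omega$.

Let $B_0$ be a small fixed ball about zero in $V_Z\otimes\C$. For $X\in F$ and $v\in B_0$, the surface $X'=X+v$ is defined. It has area at most $3$, and the triangulation of $Z$ is still good, with a larger constant. The classes $w$ and $\xi$ are unchanged, so $z$ becomes $z+v$. For each $v$, this translation preserves $\hat\nu$, lifted to triangulated blocks.

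By Lemma~\ref{good}, a given $X'$ carries boundedly many such triangulated subsurfaces. For each of them, the possible $v$ lie in a translate of $-\Omega$. By Fubini's theorem,
\[
\hat\nu(F)\,|B_0|\le C|\Omega|\;\hat\nu\{\area\le3\}\le C\delta .
\]
The total mass on the right is finite and does not depend on $\eta$. This proves the claim.

Stretching a surface horizontally by a factor in $[1,2]$ keeps a bad balanced block thick and bad. So the surfaces in $Y_\eta$ whose balanced block is thick and bad also have $\nu$-measure at most $C\delta$.

\subsection*{\it Step 5: Conclusion.}
Work in $Y_\eta$. By Lemma~\ref{box}, outside a set of measure $C\delta$ there is no non-vertical saddle connection with $|x|\le2\rho\delta$ and $|y|\le\rho$. Then Lemma~\ref{nondiv} applies with $J=[0,1/\delta]$, and $n_sZ$ is thick for at least half of the $s\in J$. By Step 4 and the invariance of $\nu$, outside a further set of measure $C\delta$, one of these thick blocks is not bad.

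So $X$ has a direction as in Step 3, whose vector satisfies $|x(w')|\le CR$ and $|y(w')|\le CR/\delta$. By Lemma~\ref{box} again, $|x(w')|\ge\delta^2/R$ outside a set of measure $C\delta$. The direction is balanced, by \eqref{filled} and because $Z'\supset X\setminus Z$. Returning to $Y$ multiplies $x(w')$ by $\eta$ and $y(w')$ by $1/\eta$. This gives the stated bounds, after choosing the sign of $w'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{moves} in rank at least two]
Let $E_j$ consist of the moves between balanced directions for which $(P,P')$ is $(Z,X\setminus Z')$ or $(X\setminus Z,Z')$, and
\[
\delta_j^b\le c\le1,\qquad\area(P\triangle P')\le\delta_j,\qquad
\bigl|\area P-\tfrac12\bigr|\le\tfrac1{100}+\delta_1+\dots+\delta_{j-1}.
\]
Here $b$ is large and $\delta_0$ is small. Property (1) is clear.

Consider two different moves of $E_j$, or of $\iota E_j$, from the same splitting. Their second directions differ. The cylinders in each have total area at least $2/5$, and lie in $Z$ up to area $\delta_j$. Since $\area Z\le3/5$, the two sets overlap in area at least $1/5-2\delta_j$. So a cylinder of area at least $1/C$ in one direction is crossed by a core in the other. This gives $|w'\times w''|\ge1/C$, and $E_j$ is a family.

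Apply Proposition~\ref{fill} with $\delta=\delta_j/2$. Let $F_j$ be the set of balanced splittings, with $P=Z$ or $P=X\setminus Z$ and with $\area P$ in the range allowed for $E_j$, whose orbit misses $E_j$ for $|s|\le S$. For a suitable power $S$ of $1/\delta_j$, we get $\nu(F_j)\le C\delta_j$.

Points of $\iota E_{j-1}$ have area in this range. If the orbit of such a point $e$ misses $E_j$ for $0\le s\le2S+1$, then $n_se\in F_j$ for $S\le s<S+c_0^3$. These orbit segments are disjoint for different $e$, which proves (3).

For (2), it is enough to show that the balanced splittings with $|\area Z-\frac12|\le\frac1{100}$ have positive measure. Indeed, that measure is at most $2S\bar\nu(E_1)+C\delta_1$. Every cylinder direction on a generic surface has a block. Otherwise $V_0$ would be spanned by classes $\gamma_D^*$ of disjoint curves, and $p(V_0)$ would be an isotropic hyperplane in $p(V)$, forcing rank one. Stretching the blocks by factors from a countable set brings the areas into the required range. These stretches are locally linear isomorphisms, so they send some set of positive $\hat\nu$-measure to a set of positive $\hat\nu$-measure with the required proportions.
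\end{proof}

\section{Rank one}\label{rankone}

In rank one, $p(V)$ is spanned by the absolute classes of $x$ and $y$. So parallel cylinders are always $\M$-parallel. By (F1) and (F2), a cylinder direction is a union of cylinders of comparable circumferences. On an area one surface one of them has area at least $1/C$. Hence the vectors of two different cylinder directions satisfy
\begin{equation}\label{cross}
|w'\times w''|\ge1/C .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{moves} in rank one]
Let generic surfaces $X_n$ converge to a disconnected $X_\infty\in\partial\M$.

\subsection*{\it Step 1: A pattern of rectangles.}
Two non-parallel cylinders on $X_\infty$ persist on $X_n$. After applying a convergent sequence of linear maps, they are vertical and horizontal. Then $X_n$ is a union of cylinders in each of these directions, with circumferences bounded above and below. Pass to a subsequence on which all widths converge, and call a cylinder \emph{wide} if its limiting width is positive.

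In each direction, the wide cylinders converge to cylinders that fill $X_\infty$. So the periods of $X_\infty$ pull back to $\alpha+i\beta$, where $\alpha$ and $\beta$ are the sums of the duals of the wide vertical and horizontal cores, weighted by their limiting widths. Fix a large $n$ for which $\alpha,\beta\in V(X_n)$, using (F5). Choose a component of $X_\infty$. Let $P$ and $P'$ be the unions of the wide vertical and wide horizontal cylinders that converge into it. Wide cylinders that converge into different components are disjoint.

Let $K=V\cap\ker p$, of dimension $k$. The space $V_0=\R\alpha\oplus K$ consists of combinations of the duals of vertical cores, and likewise $\R\beta\oplus K$ for horizontal cores. For $x\in\alpha+K$ and $y\in\beta+K$ with positive coefficients, resizing the rectangles of $X_n$ gives a surface $X(x,y)\in\M$. Its area and circumferences depend only on $\alpha$ and $\beta$. Scale $\alpha$ and $\beta$ so that the area is one and $w=(0,1)$.

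The admissible $x$ form an open convex subset of $\alpha+K$ with $\alpha$ in its closure. So those within $\delta$ of $\alpha$ contain a ball of radius $\delta/C$. The same holds for $y$. Every rectangle of $P\triangle P'$ lies in a cylinder that is not wide, so
\[
\area(P\triangle P')\le C\bigl(|x-\alpha|+|y-\beta|\bigr).
\]
For $(x,y)$ near $(\alpha,\beta)$, the areas of $P$ and $P'$ are bounded away from $0$ and $1$.

\subsection*{\it Step 2: The families.}
For odd $j$, let $E_j$ consist of the moves from $P$ to $P'$, with both choices of sign, on the generic surfaces $X(x,y)$ with $|x-\alpha|\le\delta_{j-1}$ and $|y-\beta|\le\delta_j$. For even $j$, interchange the vertical and horizontal directions.

The cross product $c$ is constant. The sets $P$ and $P'$ are unions of cylinders of definite area. So for small $\delta_0$, each is determined by the other and its own direction. With \eqref{cross}, this shows that $E_j$ is a family satisfying (1). The parametrization by $(x,y)$ is boundedly finite-to-one, and $\bar\nu$ is comparable to Lebesgue measure in these parameters. This gives (2).

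\subsection*{\it Step 3: A linear flow.}
We prove (3) for odd $j$; the other case is symmetric. Twisting the vertical cylinders defines $X(x,y)$ for all $y\in\beta+V_0$. Together with $P$, it depends only on $y$ modulo the group $\Lambda\subset V_0$ of products of full Dehn twists in these cylinders.

The group $\Lambda$ is a lattice in $V_0$ (compare \cite{Wri}). Indeed, the closure of an $n_s$-orbit in the torus of all twists is a coset of a rational subtorus. It lies in $\M$, so for almost every $x$ the tangent space of this subtorus lies in $V_0$, and it contains $x$. There are countably many rational subspaces, so $V_0$ is one of them.

Thus $n_s$ is the linear flow with velocity $x$ on the torus $(\beta+V_0)/\Lambda$ of dimension $k+1$. A point of $\iota E_{j-1}$ has $|x-\alpha|\le\delta_{j-1}$. Its orbit meets $E_j$ within bounded time once it enters a certain ball of radius $\delta_j/C$ in the torus.

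For a nonzero character $q$ of the torus, the $x$ in a bounded part of $\alpha+K$ with $|q(x)|\le\epsilon$ have measure at most $C\epsilon$. So outside a set of $x$ of measure $C\delta_j$, we have $|q(x)|\ge\delta_j^C$ for all nonzero $q$ of norm at most $\delta_j^{-k-2}$. By the Erd\H os--Tur\'an--Koksma inequality, every orbit with such a velocity enters the ball within a time that is a fixed power of $1/\delta_j$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}(1)]
Here $\M$ has rank one and all its boundary surfaces are connected. Let $X$ have area one and minimal vertical flow. We follow the argument for Masur's criterion \cite{Mas92}.

By \eqref{cross}, for small $\epsilon$ a surface has at most one direction with a cylinder of circumference less than $\epsilon$. If $g_tX$ had such a direction for all large $t$, it would be the same direction throughout. It would then be vertical, contradicting minimality. So there are $t_n\to\infty$ such that $X_n=g_{t_n}X$ has no such cylinder.

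The points of $X_n$ with injectivity radius less than a small $r$ then lie within $r$ of $\Sigma$, and have area $O(r^2)$. So a subsequence converges to a surface $X_\infty$ of area one in $\M\cup\partial\M$. It is connected.

Let $\varphi$ be continuous on $X$, and let $\varphi^*$ be the limit of its Birkhoff averages. A closed rectangle in $X_\infty\setminus\Sigma$, with horizontal and vertical sides, is a limit of rectangles $\Pi_n\subset X_n$. Seen in $X$, their widths tend to zero and their heights to infinity. By uniform continuity, the averages of $\varphi$ along any two vertical segments crossing $\Pi_n$ differ by $o(1)$. By the mean ergodic theorem, $\varphi^*$ is within $o(1)$ of this common value in $L^1(\Pi_n)$.

Overlapping rectangles give the same value up to $o(1)$. Since $X_\infty$ is connected and has full area, the value tends to $\int\varphi\,d\!\area$ for every rectangle.

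We claim that for small fixed $r$ and large $n$, no vertical segment of length $1/2$ in $X_n$ stays in the part that collapses into the $r$-neighbourhood of $\Sigma\subset X_\infty$. All points of that part are within $O(r)$ of the finite set $\Sigma\subset X_n$, so its components have diameter $O(r)$. Closing up the segment by a path of length $O(r)$ would give a closed vanishing cycle with nonzero holonomy. But by (F5), $V\cap\Ann$ contains two classes with nonzero intersection, so it maps onto $p(V)$. Therefore closed vanishing cycles have zero holonomy. This proves the claim.

So there are finitely many rectangles such that, for large $n$, every vertical segment of length one in $X_n$ crosses one of them. Now take a generic point for any ergodic invariant measure $\mu'$ on $X$. Its orbit segment of length $e^{t_n}$ has a subsegment of definite proportion that crosses one of the $\Pi_n$. The averages of $\varphi$ along these subsegments tend both to $\int\varphi\,d\mu'$ and to $\int\varphi\,d\!\area$. Hence $\mu'$ is area.
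\end{proof}

\section{Hausdorff dimension}\label{dimension}

We prove Theorem~\ref{dichotomy}(2). The upper bound is Masur's theorem \cite{Mas92}. For the lower bound, apply Theorem~\ref{moves} with a very small $\delta_1$, and put
\[
\delta_{j+1}=\delta_j^{3b+3},\qquad m_j=\bigl\lceil\delta_j^{-(j+20)b}\bigr\rceil .
\]

\subsection*{\it Step 1: A random sequence of moves.}
We build moves $e_0,e_1,\dots$ in stages. Stage $j$ consists of $2j+1$ moves, lying alternately in $E_j$ and $\iota E_j$, with the first and last in $E_j$. Let $j(k)$ be the stage of $e_k$.

Choose $e_0\in E_1$ according to the normalized measure $\bar\nu$. For $k\ge1$, independently choose $i_k$ uniformly from $\{m_j+1,\dots,2m_j\}$, where $j=j(k)$. To obtain $e_k$:
\begin{enumerate}
\item[(a)] reverse $e_{k-1}$;
\item[(b)] if a new stage is beginning, flow by $n_s$ to the first point of $E_j$;
\item[(c)] apply the $i_k$-th power of the first return map of the current family.
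\end{enumerate}
The construction \emph{fails} if (b) takes longer than $\delta_j^{-b}$, or if (c) takes longer than $m_j\delta_j^{-4b}$.

We claim that throughout stage $j$, the law of the current point on the event of no failure is at most $\delta_j^{-3b}\bar\nu$. For $e_0$ this follows from Theorem~\ref{moves}(2). Operations (a) and (c) preserve $\bar\nu$, by Lemma~\ref{reverse}. Operation (b) preserves $\bar\nu$ locally, and it is at most $(1+\delta_j^{-b}/c_0^3)$-to-one. So after it the density is at most $\delta_{j-1}^{-3b}\delta_j^{-2b}\le\delta_j^{-3b}$, as claimed.

By Theorem~\ref{moves}(3), operation (b) fails with probability at most $\delta_{j-1}^{-3b}\delta_j/c_0=\delta_{j-1}^3/c_0$. The time taken by $2m_j$ returns has integral at most $2m_j\nu(Y)$. By Markov's inequality, each operation (c) fails with probability at most $2\nu(Y)\delta_j^{b}$.

For small $\delta_1$ these probabilities sum to less than $1/2$. So there is a set of $e_0$ of positive measure for which the construction never fails on a set of sequences $(i_k)$ of positive probability. Fix such an $e_0$, and let $X$ be its surface.

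\subsection*{\it Step 2: The limiting direction.}
A successful sequence gives splittings $(w_k,P_k)$ of $X$, with $e_k$ going from the $k$-th splitting to the next. Put $c_k=w_k\times w_{k+1}$ and $u_k=|w_k|$. Let $S_k$ be the flow time from $\iota e_{k-1}$ to $e_k$. With $j=j(k)$,
\[
c_0^3m_j\le S_k\le2m_j\delta_j^{-4b},\qquad\delta_j^b\le c_k\le1/c_0 .
\]
In coordinates where $w_k=(0,1)$ and $w_{k-1}=(c_{k-1},0)$, we have $w_{k+1}=c_k(-1,S_k)$. Therefore
\[
\frac{w_{k+1}}{c_k}=S_kw_k-\frac{w_{k-1}}{c_{k-1}} .
\]
Initially $u_0\le\delta_1^{-b}u_1$. By induction, the last term has length at most $S_ku_k/2$, and
\begin{equation}\label{growth}
\delta_j^{2b}m_j\le u_{k+1}/u_k\le\delta_j^{-5b}m_j .
\end{equation}
So the directions of the $w_k$ converge to a direction $\omega$, and the angle between $w_k$ and $\omega$ is at most $C/(u_ku_{k+1})$.

By Theorem~\ref{moves}(1), $\sum_k\area(P_k\triangle P_{k+1})\le\sum_j(2j+1)\delta_{j-1}/c_0<\infty$. So the $P_k$ converge in measure to a set $P$ with area in $[c_0,1-c_0]$. By Lemma~\ref{xi}(1), the boundary of $P_k$ has length at most $Cu_k$. Its measure transverse to $\omega$ is thus at most $C/u_{k+1}$. The time $t$ flow in direction $\omega$ therefore changes $P_k$ by area at most $C|t|/u_{k+1}$, which tends to zero. Hence $P$ is invariant, and $\omega$ is not ergodic. This is the criterion of \cite[Theorem 2.1]{MS}.

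\subsection*{\it Step 3: The dimension.}
Put $M_k=\prod_{l=1}^km_{j(l)}$. Since $\log(1/\delta_j)=o(\log m_j)$, \eqref{growth} gives $u_{k+1}\le M_k^{1+o(1)}$, uniformly over successful sequences. The ratio $\log m_{j+1}/\log m_j$ is bounded and the stages get longer, so $M_{k+1}=M_k^{1+o(1)}$.

Suppose two successful sequences first differ at $i_k$, and mark the second by primes. Their moves $e_k$ and $e_k'$ are different moves of one family from the same splitting. So the directions of $w_{k+1}$ and $w'_{k+1}$ differ by at least $c_0/(u_{k+1}u'_{k+1})$. By \eqref{growth},
\[
u'_{k+1}\le\delta_j^{-7b}u_{k+1},\qquad u_{k+2}\ge\delta_j^{-19b}u_{k+1},
\]
and the same holds with the sequences interchanged. So the limiting directions differ by at least $c_0/(2u_{k+1}u'_{k+1})$.

Fix $\epsilon>0$. For large $k$, successful sequences whose limits lie in one arc of length $M_k^{-2-\epsilon}$ agree in their first $k$ terms. They have probability at most $1/M_k$. Since $M_{k+1}=M_k^{1+o(1)}$, the law of $\omega$ gives mass at most $r^{1/(2+2\epsilon)}$ to every arc of small length $r$. Its total mass is positive. By the mass distribution principle, the non-ergodic directions of $X$ have dimension at least $1/2$. Only countably many directions are not minimal, and we discard them.

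\subsection*{\it Step 4: Almost every surface and every arc.}
Call a direction on $X$ \emph{rich} if each of its neighbourhoods meets the minimal non-ergodic directions in dimension $1/2$. The rich directions form a closed set, equivariant under $SL(2,\R)$. The relevant sets of surfaces are measurable by \cite{MM}.

By Step 3 and compactness of the circle, a set of surfaces of positive $\mu$-measure has a rich direction. By rotation invariance, so does a set of positive measure with that direction within $\pi/4$ of the vertical. By ergodicity of $g_t$, for almost every $X$ the surface $g_tX$ lies in this set for arbitrarily large $t$. Then the rich directions of $X$ accumulate at the vertical, so the vertical is rich.

By Fubini's theorem, on almost every $X$ almost every direction is rich. The set is closed, so every direction is rich. This proves Theorem~\ref{dichotomy}. \qed

\section{Interval exchanges}\label{iet}

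A component of a stratum of abelian differentials of genus $g$ has rank $g$. The orientation covers of a component of a stratum of non-square quadratic differentials, with all preimages of singular points marked, form an orbit closure. Its space $V$ is the anti-invariant cohomology. If the quadratic differentials have genus $g$ and $o$ singularities of odd order, the rank is $g+o/2-1$, and the covers have genus $2g-1+o/2$.

The strata $\Q(1,-1)$ and $\Q(4)$ are empty \cite{Lan}. So, up to marked points, rank one occurs only for $\Q(-1^4)$, $\Q(2,-1,-1)$ and $\Q(2,2)$. In the first case the covers are tori.

The other two strata are connected and hyperelliptic \cite{Lan}: their surfaces are double covers of a sphere in $\Q(-1^4)$. The orientation cover is the fibre product of two double covers of that sphere. One is the torus branched at the four poles. The other is branched at two points, which are both free for $\Q(2,2)$, while one is a pole for $\Q(2,-1,-1)$. When these two points collide, the surface converges to two disjoint tori. So in all these strata, abelian or quadratic, the orbit closure is separable as soon as its surfaces have genus at least two.

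\begin{proof}[Proof of Corollary~\ref{constant}]
The abelian case is Theorem~\ref{dichotomy}. For a quadratic stratum of rank at least two, the deck involution acts by $-1$ on $V$, so it permutes the blocks in each direction. It fixes the block of a balanced direction, which is unique. Hence the sets $P_k$ and $P$ of Section~\ref{dimension} descend to the quadratic differential, and its foliation is not ergodic. Step 4 there applies unchanged to these directions.

In rank one, a foliation without saddle connections lifts to a minimal flow. Its transverse measures embed in an isotropic subspace of $p(V)$ \cite{Kat}, which has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exchanges}]
The case of the torus is the Kronecker--Weyl theorem, so let $\tilde g(\pi)\ge2$. We pass between directions and widths by slicing, as in \cite{AC}. Let $L$ be the linear span of $W(\pi)$, of dimension $n=\dim W(\pi)+1$.

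By irreducibility there is a nonempty open cone $\Theta\subset L$ of suspension data; see \cite{Vee} and \cite[Theorem 3.2]{BL}. For positive $\lambda\in L$ and $\tau\in\Theta$, the exchange with widths $\lambda$ is a return map of the vertical flow on a translation surface $X(\lambda,\tau)$, to a transversal that meets all infinite leaves. The vectors $\lambda+i\tau$ are period coordinates on one of the separable orbit closures above. Moreover $X(\lambda+s\tau,\tau)$ is a horizontal shear of $X(\lambda,\tau)$. So the exchanges along a line parallel to $\tau$ correspond to the directions on a single surface.

Let $U$ be an open cone of positive widths. By Theorem~\ref{dichotomy} and Fubini's theorem, there is $\tau\in\Theta$ such that almost every line parallel to $\tau$ through $U$ meets the minimal non-ergodic widths in $U$ in dimension $1/2$. By Marstrand's theorem \cite[Chapter 7]{Fal}, these widths have dimension at least $n-1/2$.

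Suppose that the Borel set of non-uniquely ergodic widths had dimension greater than $n-1/2$. By the slicing theorem \cite[Theorem 10.10]{Mat}, for almost every $\tau\in L$ some line parallel to $\tau$ would meet it in dimension greater than $1/2$. For $\tau\in\Theta$ this contradicts Masur's bound \cite{Mas92}.

Both sets are cones, so normalizing the widths lowers their dimensions by one.
\end{proof}

\end{document}
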